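\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\G}{\mathsf G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\g}{\mathfrak g}
\newcommand{\bl}{\mathsf b}
\newcommand{\rd}{\mathsf r}
\newcommand{\sm}{\mathsf m}
\newcommand{\st}{\mathsf t}
\newcommand{\sL}{\mathsf L}
\newcommand{\M}{\mathcal M}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Uniqueness of the Random-Cluster Measure on Amenable Graphs:\\
The Full Range $1\le q\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
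We prove that the random-cluster model with cluster weight $q\in[1,2]$ has a single
infinite-volume measure at every temperature, on every amenable transitive graph and for all
invariant summable couplings. The case $q=2$ is Raoufi's classification of the invariant Gibbs
states of the Ising model, and the general case answers a question he asked. The range is
optimal on every such graph: for each real $q>2$ we construct couplings whose free and wired
measures differ. A main ingredient is an extension of the GHS inequality to all $q\in[1,2]$.
\end{abstract}

\section{Introduction}

\paragraph{Motivation and history of the problem.}
Let $\G$ be an infinite, connected, locally finite transitive graph with origin $0$. We call
any pair $e=\{x,y\}$ of distinct vertices an edge, and give it a coupling $J_e\ge0$. For
$q\ge1$, $\beta\in[0,\infty)$ and finite $\Lambda\subset\G$, the free random-cluster measure on
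the edges inside $\Lambda$ is
\[
\phi^0_{\Lambda,\beta}[\omega]\ \propto\ q^{k(\omega)}\prod_e(\ee^{\beta J_e}-1)^{\omega_e},
\]
where $k(\omega)$ is the number of clusters. The wired measure $\phi^1_{\Lambda,\beta}$ is
defined in the same way after merging $\G\setminus\Lambda$ into one extra vertex. As
$\Lambda\uparrow\G$ these measures converge monotonically to $\phi^0_\beta$ and $\phi^1_\beta$.
The measure $\phi^0_\beta$ satisfies the DLR equations, and every solution of these equations
lies stochastically between $\phi^0_\beta$ and $\phi^1_\beta$; see \cite{Gri06,HJL}. So the
infinite-volume measure is unique whenever $\phi^0_\beta=\phi^1_\beta$.

On an amenable graph, convexity gives this equality outside a countable set of $\beta$
\cite{Leb,Gri95}. The difficulty is to show that the exceptional set is empty. For $q=2$,
Lebowitz \cite{Leb} showed that this amounts to proving that all invariant Ising Gibbs states
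are mixtures of the plus and minus states. For the nearest-neighbor model this is due to
Aizenman and Higuchi on $\Z^2$ \cite{Aiz,Hig}. On $\Z^d$ it is due to Bodineau \cite{Bod} below
the critical temperature, and follows from \cite{AF,ADS} at criticality. Raoufi \cite{Rao}
proved it on all amenable transitive graphs, using random currents. Later work treats the
$\varphi^4$ model on graphs of polynomial growth \cite{GPPS} and other graphical
representations of the Ising model \cite{HK1,HK2}.

Much less is known for other values of $q$. For the nearest-neighbor model on $\Z^2$,
uniqueness holds at all temperatures exactly when $q\le4$ \cite{DST,DGHMT}. For integer $q\ge3$
it fails in high dimension \cite{BC} and for Kac interactions \cite{GM}. On the complete graph
the transition is continuous exactly when $q\le2$ \cite{BGJ}. Raoufi asked whether his theorem
holds for all $q\in[1,2]$ \cite[Question 4]{Rao}. To our knowledge, for $1<q<2$ this was open
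even for the nearest-neighbor model on $\Z^d$, in every dimension $d\ge3$.

\paragraph{Statement of the result.}
Fix a transitive group $\Gamma$ of automorphisms of $\G$. Call $J$ \emph{admissible} if it is
nonnegative, $\Gamma$-invariant, and $|J|:=\sum_yJ_{0y}<\infty$. Recall that $\G$ is
\emph{amenable} if it has a F\o lner sequence, that is, finite sets $\Lambda$ with
$|\partial\Lambda|/|\Lambda|\to0$.

\begin{theorem}\label{thm:main}
Let $\G$ be an amenable transitive graph, let $J$ be admissible, and let $1\le q\le2$. Then
$\phi^0_\beta=\phi^1_\beta$ for every $\beta\ge0$. In particular there is exactly one
infinite-volume random-cluster measure.
\end{theorem}

No irreducibility of $J$ is assumed. Amenability cannot be dropped, as regular trees show
\cite[Section 4]{Rao}. The bound $q\le2$ cannot be improved on any graph.

\begin{theorem}\label{thm:sharp}
For every amenable transitive graph $\G$ and every real $q>2$ there are admissible couplings,
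positive on all pairs of neighbors, and $\beta>0$ such that $\phi^0_\beta\ne\phi^1_\beta$.
\end{theorem}

Two stochastically ordered measures with the same one-edge marginals coincide. Theorem
\ref{thm:main} therefore reduces to the following statement.

\begin{proposition}\label{prop:main}
Under the assumptions of Theorem \ref{thm:main},
$\phi^0_\beta[\omega_e]=\phi^1_\beta[\omega_e]$ for every edge $e$ with $J_e>0$.
\end{proposition}

The proof uses a correlation inequality which, for $q=2$, is that of Griffiths, Hurst and
Sherman \cite{GHS}.

\begin{theorem}[GHS inequality]\label{thm:ghs}
Let $\phi$ be the random-cluster measure with $1\le q\le2$ on a finite graph with arbitrary
nonnegative couplings, in which each vertex $x$ is also joined to a ghost vertex $\g$ by an
edge of weight $\ee^{H_x}-1$, $H_x\ge0$. Then
$\partial_{H_y}\partial_{H_z}\phi[x\lr\g]\le0$ for all $x,y,z$.
\end{theorem}

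\paragraph{Consequences.}
For $q=2$ and irreducible $J$, Theorem \ref{thm:main} and Lebowitz's criterion give back the
main theorem of \cite{Rao}. For general $q$, the edge marginals of $\phi^0_\beta$ are
left-continuous in $\beta$ and those of $\phi^1_\beta$ are right-continuous. Formula
\eqref{eq:psi} below then rules out latent heat.

\begin{corollary}
Under the assumptions of Theorem \ref{thm:main}, the free energy is continuously differentiable
in $\beta\in(0,\infty)$.
\end{corollary}

On $\Z^d$ the wired percolation probability is right-continuous, and the free one is
left-continuous away from the critical point $\beta_c$ \cite[Theorem 5.16]{Gri06}.

\begin{corollary}
For the nearest-neighbor model on $\Z^d$ with $d\ge2$ and $1\le q\le2$, the function
$\beta\mapsto\phi^1_\beta[0\lr\infty]$ is continuous at every $\beta\ne\beta_c$.
\end{corollary}

\paragraph{About the proof.}
We study the model at inverse temperature $\beta-\eps$ in a field $\eps h$, and let $\eps\to0$.
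As $h$ grows, the limit moves from the free to the wired measure. We show that it does not
depend on $h$. For $q=2$ this follows quickly from the Lee--Yang theorem, which gives a proof
of Raoufi's theorem without random currents.

For $q<2$ we consider the magnetization $m$, which is concave in $h$ by Theorem \ref{thm:ghs}.
Suppose the limit depends on $h$. We show that if $-m''\ge rm'$ holds for all local
modifications of the graph, then it holds with $r$ increased by a fixed amount. Hence $m''$
diverges on a set of positive measure, which is impossible for a bounded concave function.

Section 2 contains the finite-volume inequalities. Proposition \ref{prop:main} is proved in
Section 3 and Theorem \ref{thm:sharp} in Section 4. Section 5 lists some open questions.

\section{Two-Color Representation}

Let $q>1$ and put $\lambda=q-1$, $a=1/q$, $b=\lambda/q$. A \emph{network} $N$ is a finite set
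$V$ with couplings $K_e\ge0$ on its pairs and a field $H_x\ge0$ on its vertices. Set
\[
Z(N)=\sum_\omega\prod_e(\ee^{K_e}-1)^{\omega_e}\prod_{C}\big(\ee^{H(C)}+\lambda\big),
\qquad H(C)=\sum_{x\in C}H_x,
\]
where $C$ runs over the clusters of $\omega$. Expanding the last product colors each cluster
\emph{blue}, with weight $\ee^{H(C)}$, or \emph{red}, with weight $\lambda$. This is the fuzzy
Potts model; see \cite{Hag}. We write $\av\cdot$ for the law of the colored configuration,
$\delta_x$ for the indicator that $x$ is blue, and use semicolons for joint cumulants.

Let $\phi$ be the measure with a ghost from Theorem \ref{thm:ghs}; under $\phi$, paths may use
$\g$. The coloring is obtained from $\phi$ by making the cluster of $\g$ blue, and each other
cluster blue with probability $a$. With $p_e=1-\ee^{-K_e}$, we have the standard identities
\begin{align*}
m_x&:=\partial_{H_x}\log Z=\av{\delta_x}=a+b\,\phi[x\lr\g],&
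\chi_{xy}&:=\partial_{H_y}m_x=\av{\delta_x;\delta_y},\\
\tau_{xy}&:=\partial_{K_{xy}}\log Z=a+b\,\phi[x\lr y],& \phi[\omega_e]&=p_e\tau_e .
\end{align*}

Write $N\setminus e$ for $N$ with $K_e$ set to zero, and $N-A$ for $N$ with the vertices of $A$
removed. Let $N^v$ be $N-v$ with field $H_y+K_{vy}$; we say that $v$ is \emph{pinned}. After
summing over the edges inside it, a blue set $W$ has weight $\exp(H(W)+\sum_{e\subset W}K_e)$.
Hence, given $\delta_v=1$, the other colors and the red clusters are distributed as in $N^v$.
Pinning is also the limit $H_v\to\infty$.

\begin{lemma}\label{lem:basic}
In every network the following hold.
\begin{itemize}
\item[(i)] $m_x$ and $\tau_e$ are nondecreasing in all couplings and fields. Thus
$\chi_{xy}\ge0$.
\item[(ii)] $\chi_{xy}(N\setminus e)\le\ee^{K_e}\chi_{xy}(N)$.
\item[(iii)] $\partial_{H_z}\tau_{xy}\le\chi_{xz}+\chi_{yz}$.
\item[(iv)] If $q\le2$, then $\chi_{xy}\le ab\,(\phi[x\lr y]-\phi[x\lr\g]\,\phi[y\lr\g])$.
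\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from the FKG inequality. For (ii), condition on $\omega_e$. Both conditional
laws come from networks, and the conditional means increase with $\omega_e$. Therefore
$\chi_{xy}(N)\ge\phi[\omega_e=0]\,\chi_{xy}(N\setminus e)$, and
$\phi[\omega_e=0]\ge\ee^{-K_e}$.

For (iii), condition on the vertex set $C$ of the cluster of $\g$. The conditional mean of
$\mathbf1_{x\lr\g}+\mathbf1_{y\lr\g}-\mathbf1_{x\lr y}$ is $1$ if $C$ meets $\{x,y\}$. Otherwise
it is minus the probability of $x\lr y$ in the zero-field model on $V\setminus C$. This is an
increasing function of $C$ that does not involve $H$. So $m_x+m_y-\tau_{xy}$ is nondecreasing
in $H$.

Finally, $\chi_{xy}=ab\,\phi[x\lr y\not\lr\g]+b^2\operatorname{Cov}_\phi(\mathbf1_{x\lr\g},
\mathbf1_{y\lr\g})$. The covariance is nonnegative and $b\le a$, which gives (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ghs}]
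By continuity we may take $q>1$. We prove $\av{\delta_x;\delta_y;\delta_z}\le0$ by induction on
$|V|$, and then on the number of vertices with positive field. In zero field,
\[
\av{\delta_x;\delta_y;\delta_z}=ab(b-a)\,\phi[x\lr y\lr z]\le0 .
\]
Suppose $H_v>0$. Let $\av\cdot_0$ be the measure with $H_v$ set to zero, and let
$\av\cdot_1=\av{\,\cdot\mid\delta_v=1}_0$. The induction hypothesis applies to both, and
\begin{equation}\label{eq:mix}
\av\cdot=(1-\pi)\av\cdot_0+\pi\av\cdot_1,\qquad
\pi=\frac{\vartheta m}{1+\vartheta m},\quad \vartheta=\ee^{H_v}-1,\quad m=\av{\delta_v}_0 .
\end{equation}
Put $\Delta_x=\av{\delta_x}_1-\av{\delta_x}_0\ge0$ and
$\Delta_{yz}=\av{\delta_y;\delta_z}_1-\av{\delta_y;\delta_z}_0$. For all $y,z$, the hypothesis
gives
\[
m\,(\Delta_{yz}+\Delta_y\Delta_z)=\av{\delta_v;\delta_y;\delta_z}_0\le0 .
\]
The third cumulant of the mixture \eqref{eq:mix} equals
\begin{multline*}
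(1-\pi)\av{\delta_x;\delta_y;\delta_z}_0+\pi\av{\delta_x;\delta_y;\delta_z}_1\\
+\pi(1-\pi)\big[\Delta_x\Delta_{yz}+\Delta_y\Delta_{xz}+\Delta_z\Delta_{xy}
+(1-2\pi)\Delta_x\Delta_y\Delta_z\big].
\end{multline*}
The first two terms are nonpositive, and the bracket is at most
$(-2-2\pi)\Delta_x\Delta_y\Delta_z\le0$.
\end{proof}

For the rest of this section let $1<q\le2$, and give the network a \emph{root} $o$. Let
$\av\cdot^\bl$ and $\av\cdot^\rd$ be the measures conditioned on $o$ being blue and red. They
do not depend on $H_o$. Let $I_y$ indicate that $y$ is in the cluster of $o$. For $q=2$ the
next lemma is a form of an inequality of Graham \cite{Gra}.

\begin{lemma}\label{lem:br}
For $\gamma\in\{0,1-\lambda\}$ and all $y,z$,
$\ \av{\delta_y;\delta_z}^\bl\le\av{\delta_y+\gamma I_y;\delta_z}^\rd$.
\end{lemma}

\begin{proof}
Take $H_o=0$ and use the same induction, for both values of $\gamma$ at once. In zero field,
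$\omega$ has law $\phi$ under both conditionings. Put $d=\phi[y\lr z\not\lr o]$ and
$k=\operatorname{Cov}_\phi(I_y,I_z)\ge0$. The left side is $ab\,d+b^2k$ and the right side is
$ab\,d+(a^2-a\gamma)k$. Since $a^2-a(1-\lambda)=b^2$, the inequality holds.

Suppose $H_v>0$. The decomposition \eqref{eq:mix} applies to each conditioned measure, with the
same $\vartheta$. For any function $f$ it gives
\[
\av{f;\delta_z}=(1-\pi)\av{f;\delta_z}_0+\pi\av{f;\delta_z}_1
+\frac{\vartheta}{m(1+\vartheta m)^2}\av{f;\delta_v}_0\av{\delta_z;\delta_v}_0 .
\]
Take $f=\delta_y$ in the blue case and $f=\delta_y+\gamma I_y$ in the red case. As
$\chi_{ov}\ge0$, we have $m^\bl\ge m^\rd$ and $\pi^\bl\ge\pi^\rd$. With the induction
hypothesis, this shows that each of the three nonnegative factors of the last blue term is at
most its red counterpart. Theorem \ref{thm:ghs} in $N^o$ gives
$\av{\delta_y;\delta_z}_1^\bl\le\av{\delta_y;\delta_z}_0^\bl$. So replacing $\pi^\bl$ by
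$\pi^\rd$ can only increase the sum of the first two blue terms. The induction hypothesis now
applies to each of them.
\end{proof}

\paragraph{Notation.}
Networks now carry a \emph{direction} $w\in[0,\infty)^V$, and a prime denotes the derivative
with respect to the field in the direction $w$. Thus
\[
X(N):=(\log Z)'=\sum_xw_xm_x
\]
is nondecreasing in the couplings, the field and the vertex set. Write
$Z=Z^\bl+\lambda Z^\rd$, where $Z^\bl=\ee^{H_o}Z(N^o)$ is the weight of $\{\delta_o=1\}$. For
$r\in\mathbb R$ define
\[
\ell=\log\frac{Z^\bl}{Z^\rd},\qquad U=X(N-o)-(\log Z^\rd)',\qquad
Q_r=-\ell''+\big((1-\lambda)U-r\big)\ell' .
\]
Since $m_o=1/(1+\lambda\ee^{-\ell})$, we have $\ell'\ge0$, so $Q_r$ is nonincreasing in $r$.
For $y\ne o$, let $N/y$ be the network in which $y$ is merged into the root; couplings, fields
and directions are added.

\begin{lemma}\label{lem:root}
Let $y\neq o$, $\mu=\partial_{K_{oy}}\log Z^\bl=m_y(N^o)$ and
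$\nu=\partial_{K_{oy}}\log Z^\rd$. Then:
\begin{itemize}
\item[(i)] $\log(\mu/\nu)=\ell(N/y)-\ell(N)\ge0$ and $0\le\mu'\le-\lambda\nu'$.
\item[(ii)] $\ell''\le0$. If $H\ge hw$ off the root, with $h>0$, then
$\ell'\le w_o+h^{-1}\sum_zK_{oz}$.
\item[(iii)] $0\le X(N^o)-X(N-o)\le U$.
\item[(iv)] $-m_o''-r\,m_o'\ge m_o(1-m_o)\,Q_{r-(1-\lambda)(X(N)-X(N-o))}$ for every $r$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\partial_{K_{oy}}Z^\bl(N)=\ee^{K_{oy}}Z^\bl(N/y)$, and likewise for $Z^\rd$. This
gives the identity. Its sign follows because merging increases $m_o$. Equivalently,
differentiating in $K_{oy}$ amounts to computing the cluster weights with $\{o,y\}$ opened.
When $I_y=0$, this divides a term of $Z^\rd$ by $\ee^{H(C)}+\lambda$, where $C$ is the cluster
of $y$. Hence
\[
\lambda\nu=\av{\lambda I_y+(1-\delta_y-I_y)}^\rd=1-\av{\delta_y+(1-\lambda)I_y}^\rd ,
\]
and Lemma \ref{lem:br} with $\gamma=1-\lambda$ gives $\mu'\le-\lambda\nu'$.

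(ii) Lemma \ref{lem:br} with $\gamma=0$ gives $\ell''\le0$. The function $\ell-H_o$ does not
depend on $H_o$ and vanishes when the root is isolated. Also
$\partial_{K_{oy}}\ell=\mu-\nu\in[0,1]$. So $0\le\ell-H_o\le\sum_zK_{oz}$ for every field, and
concavity between the fields $H-hw$ and $H$ gives the bound.

(iii) Both quantities vanish when the root is isolated. Their derivatives in $K_{oy}$ are
$\mu'$ and $-\nu'$, so (i) applies.

(iv) We have $m_o'=m_o(1-m_o)\ell'$ and $-m_o''=m_o(1-m_o)\big(-\ell''+(2m_o-1)\ell'^2\big)$.
Now $m_o\ge1/q$ means $2m_o-1\ge(1-\lambda)m_o$. It remains to note that
$m_o\ell'=X(N)-(\log Z^\rd)'=U+X(N)-X(N-o)$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}

The cases $q=1$ and $\beta=0$ are trivial, so let $1<q\le2$ and $\beta>0$. Write
$J(A,B)=\sum_{x\in A,y\in B}J_{xy}$.

Let $N(\Lambda,\beta,H)$ be the network on $\Lambda$ with couplings $\beta J$ and constant
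field $H$. As $\Lambda\uparrow\G$, its $m_x$ and $\tau_e$ increase to $\Gamma$-invariant limits
$m(\beta,H)$ and $\tau_e(\beta,H)$. These are nondecreasing in both variables and
left-continuous in $\beta$. Put $E=\frac12\sum_yJ_{0y}\tau_{0y}$. Along a F\o lner sequence,
most vertices are far from the boundary. Hence $|\Lambda|^{-1}\log Z$ converges to
\begin{equation}\label{eq:psi}
\psi(\beta,H)=\log(\ee^H+\lambda)+\int_0^\beta E(s,H)\,ds
=\psi(\beta,0)+\int_0^Hm(\beta,s)\,ds .
\end{equation}

Now fix $\beta$ and let $\tau^0_e=\tau_e(\beta,0)$. The wired model on $\Lambda$ is the network
with the extra field $\beta J(x,\G\setminus\Lambda)$. At $H=0$, its $m_x$ and $\tau_e$ decrease
to limits $m^1$ and $\tau_e^1$. We must show that $\tau^0_e=\tau^1_e$. The extra field changes
$\log Z$ by $o(|\Lambda|)$. Therefore $\psi(\beta,H)-\psi(\beta,0)\ge Hm^1$, and so
\begin{equation}\label{eq:m1}
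m(\beta,H)\ge m^1\qquad\text{for all }H>0 .
\end{equation}

Take $\eps_n\downarrow0$ and $\Lambda_n\uparrow\G$, and set
\[
\beta_n=\beta-\eps_n,\qquad N_n(h)=N(\Lambda_n,\beta_n,\eps_nh),\qquad w\equiv\eps_n .
\]
A prime is then a derivative in $h$. By Theorem \ref{thm:ghs}, $m_x$ is concave in $h$. So
$0\le m_x'\le1/h$, and $0\le\tau_e'\le2/h$ by Lemma \ref{lem:basic}(iii). By this
equicontinuity we can choose $\eps_n$ so that the limits
\[
\sm(h)=\lim_nm(\beta_n,\eps_nh),\qquad \st_e(h)=\lim_n\tau_e(\beta_n,\eps_nh)
\]
exist for all $h>0$ and all $e$. We then let $\Lambda_n$ grow so fast that $m_x(N_n(h))$ and
$\tau_e(N_n(h))$ have the same limits, for all $x$, $e$ and $h>0$. Lemma \ref{lem:basic}(iii)
gives
\begin{equation}\label{eq:tm}
0\le\st_e(h_2)-\st_e(h_1)\le2\big(\sm(h_2)-\sm(h_1)\big)\qquad(h_1\le h_2).
\end{equation}

\begin{lemma}\label{lem:ends}
Let $\theta=\phi^0_\beta[0\lr\infty]$ and $h>0$.
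\begin{itemize}
\item[(i)] $\st_e(h)\ge\tau^0_e$ and $\sum_yJ_{0y}(\st_{0y}(h)-\tau^0_{0y})\le2h$.
\item[(ii)] If $h>|J|$, then $\sm(h)=m^1$ and $\st_e(h)=\tau_e^1$.
\item[(iii)] $\sm(h)\ge a+b\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first bound follows from monotonicity and left-continuity. The second follows from
\begin{align*}
\eps E(\beta-\eps,\eps h)&\le\psi(\beta,\eps h)-\psi(\beta-\eps,\eps h)\\
&\le\eps h+\psi(\beta,0)-\psi(\beta-\eps,0)\le\eps h+\eps E(\beta,0).
\end{align*}

(ii) By Lemma \ref{lem:basic}(iii),
$\partial_\beta m_x=\sum_eJ_e\partial_{H_x}\tau_e\le|J|\,\partial_Hm_x$ in finite volume; compare
\cite{ABF}. With \eqref{eq:m1} this gives
$m(\beta-\eps,\eps h)\ge m(\beta,\eps(h-|J|))\ge m^1$. Next fix $\Lambda$ and pin
$\Lambda_n\setminus\Lambda$ in $N_n(h)$. The resulting network converges to the wired one on
$\Lambda$. Apply Lemma \ref{lem:basic}(i) and (iii), let $n\to\infty$, and then let
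$\Lambda\uparrow\G$. We get $0\le\tau^1_e-\st_e(h)\le2(m^1-\sm(h))$, and (ii) follows.

(iii) We have
\[
\frac{Z(N(\Lambda,\beta-\eps,H))}{Z(N(\Lambda,\beta,0))}
=\phi^0_{\Lambda,\beta}\Big[\prod_e\Big(\frac{\ee^{(\beta-\eps)J_e}-1}{\ee^{\beta J_e}-1}
\Big)^{\omega_e}\prod_C(a\ee^{H|C|}+b)\Big].
\]
Apply Jensen's inequality to the logarithm. Since $s\mapsto1-\ee^{-sJ_e}$ is concave, the edge
$e$ contributes at least $-\eps J_e\tau^0_e\beta/(\beta-\eps)$. A cluster contributes at least
$aH|C|$, and at least $(H-k^{-1}\log q)|C|$ if $|C|\ge k$. Take the limit along a F\o lner
sequence and then let $k\to\infty$. This gives
\[
\psi(\beta-\eps,H)-\psi(\beta,0)\ge-\frac{\eps\beta}{\beta-\eps}E(\beta,0)+H(a+b\theta).
\]
Also $\psi(\beta,0)-\psi(\beta-\eps,0)\ge\eps E(\beta-\eps,0)$. Adding the two bounds at
$H=\eps h$ and using left-continuity, we obtain
\[
\eps h\,m(\beta-\eps,\eps h)\ge\psi(\beta-\eps,\eps h)-\psi(\beta-\eps,0)
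\ge\eps h(a+b\theta)-o(\eps).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:decay}
For each $z$, the quantity $\bar\chi_{yz}=\sup_{h>0}\limsup_n\chi_{yz}(N_n(h))$ tends to $0$ as
$y\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal E_y$ be the event that an open path in $\G$ leads from $y$ out of the ball
$B_R(y)$. Let $z\notin B_R(y)$ and $S=B_R(y)\cup B_R(z)$. If $y\lr z$, then either
$\mathcal E_y\cap\mathcal E_z$ occurs, or a ghost edge at $S$ is open. The latter has
probability $o(1)$ as $n\to\infty$.

Couple $N_n(h)$ monotonically with $N_n(0)$, which is dominated by $\phi^0_\beta$ and converges
to it. By Lemma \ref{lem:ends}(i), the two configurations differ on an edge meeting $S$ with
probability at most $2\beta|S|h+o(1)$. Lemmas \ref{lem:basic}(iv) and \ref{lem:ends}(iii) now
give
\[
\limsup_n\chi_{yz}(N_n(h))\le
ab\big(\phi^0_\beta[\mathcal E_y\cap\mathcal E_z]-\theta^2+2\beta|S|h\big).
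\]
The left side is nonincreasing in $h$ by Theorem \ref{thm:ghs}. Letting $h\downarrow0$ yields
$\bar\chi_{yz}\le ab(\phi^0_\beta[\mathcal E_y\cap\mathcal E_z]-\theta^2)$.

If $D$ is a decreasing event of the edges inside $\Lambda$, and $D_1$ is a local event of the
other edges, then $\phi^0_\beta[D\cap D_1]\le\phi^0_{\Lambda,\beta}[D]\,\phi^0_\beta[D_1]$.
Approximating the complements of $\mathcal E_z$ and $\mathcal E_y$ by local events, we get
$\limsup_{y\to\infty}\phi^0_\beta[\mathcal E_y\cap\mathcal E_z]\le
\phi^0_\beta[\mathcal E_0]^2$. This tends to $\theta^2$ as $R\to\infty$.
\end{proof}

The next three lemmas concern $1<q<2$. The first one is a finite-volume statement. Fix
$r\ge0$, $\kappa>0$, $M\ge1$ and a finite set $\Pi$ of edges not containing $o$. Consider
networks with $\ee^{K_e}\le M$ for $e\in\Pi$, and define
\[
\operatorname{cap}_e(N)=X(N)-X(N\setminus e)\ge0,\qquad
\Phi(N)=\min\Big\{\kappa,\ \min_{e\in\Pi}\operatorname{cap}_e(N)\Big\}.
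\]
Here $\operatorname{cap}_e(N)=0$ if an endpoint of $e$ is missing from $N$. If $N_+$ is obtained
from $N$ by raising the field, then
\begin{align}
\Phi(N)&\le\Phi(N-y)+X(N)-X(N-y),\label{eq:phi1}\\
\Phi(N)&\le\Phi(N_+)+M\big(X(N_+)-X(N)\big).\label{eq:phi2}
\end{align}
The first bound holds because $X(N\setminus e)\ge X((N-y)\setminus e)$. For the second,
integrating Lemma \ref{lem:basic}(ii) gives
$X(N_+\setminus e)-X(N\setminus e)\le M(X(N_+)-X(N))$, and $X(N)\le X(N_+)$. Put
\[
c=(1-\lambda)/M,\qquad Q(N,o)=Q_{r+c\,\Phi(N-o)}(N,o).
\]

\begin{lemma}\label{lem:key}
With $y,\mu,\nu$ as in Lemma \ref{lem:root},
\[
\partial_{K_{oy}}Q(N,o)\ \ge\ \nu\,\big(Q(N/y,o)-Q(N,o)\big)+(\mu-\nu)(1-\mu)\,Q(N^o,y).
\]
\end{lemma}

\begin{proof}
Write $\partial=\partial_{K_{oy}}$ and $Q=-\ell''-\rho\ell'$, where
$\rho=r+c\,\Phi(N-o)-(1-\lambda)U$. Tildes refer to $(N/y,o)$. Put $\alpha=-\nu'/\nu$ and
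$\zeta=\mu'/\mu$. Lemma \ref{lem:root}(i) gives
\[
0\le\zeta\le\lambda\alpha,\qquad \tilde\ell'=\ell'+\alpha+\zeta,\qquad
\frac{\nu''}\nu=\frac{\mu''}\mu+\ell''-\tilde\ell''+\alpha^2-\zeta^2 .
\]
Moreover $\partial\ell=\mu-\nu$ and $\partial\rho=-(1-\lambda)\nu\alpha$. Substituting, we find
\begin{equation}\label{eq:dQ}
\partial Q=\frac{\mu-\nu}\mu(-\mu''-\rho\mu')+\nu(-\tilde\ell''-\rho\tilde\ell')-\nu Q
+\nu(\alpha^2-\zeta^2)+(1-\lambda)\nu\alpha\ell' .
\end{equation}

Consider the first term. Lemma \ref{lem:root}(iii) with \eqref{eq:phi2}, followed by
\eqref{eq:phi1}, gives
\[
\rho\le r+c\,\Phi(N^o)\le r+c\,\Phi(N^o-y)+(1-\lambda)\big(X(N^o)-X(N^o-y)\big).
\]
Lemma \ref{lem:root}(iv), applied to $N^o$ rooted at $y$, therefore yields
$-\mu''-\rho\mu'\ge\mu(1-\mu)\,Q(N^o,y)$.

Consider the second term. Since $(\log\tilde Z^\rd)'=(\log Z^\rd)'-\alpha$,
\[
\tilde U=U+\alpha-\big(X(N-o)-X(N-o-y)\big).
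\]
So \eqref{eq:phi1} gives $\tilde\rho\ge\rho-(1-\lambda)\alpha$, and hence
$-\tilde\ell''-\rho\tilde\ell'\ge Q(N/y,o)-(1-\lambda)\alpha(\ell'+\alpha+\zeta)$.

Insert both bounds in \eqref{eq:dQ}. The terms that do not appear in the statement add up to
$\nu(\alpha+\zeta)(\lambda\alpha-\zeta)\ge0$.
\end{proof}

We now make the assumption, to be refuted, that
\begin{equation}\label{eq:enemy}
\st_{e_0}\text{ is not constant, for some edge $e_0\ni0$ with }J_{e_0}>0. \tag{$*$}
\end{equation}
For each vertex $v$, fix an edge $e_v\ni v$ in the $\Gamma$-orbit of $e_0$.

In any network $\operatorname{cap}_e=L_e'$, where
$L_e=\log(Z(N)/Z(N\setminus e))=-\log(1-p_e\tau_e)$. For $v\in e$, the two functions
\begin{equation}\label{eq:concave}
\log m_v\qquad\text{and}\qquad L_e+\log m_v=H_v+\log Z(N^v)-\log Z(N\setminus e)
\end{equation}
are concave in the direction $w$, by Theorem \ref{thm:ghs}. For the second one, note that $N^v$
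arises from $N\setminus e$ by raising fields, so its covariances are smaller.

It follows that $\sL=-\log\big(1-(1-\ee^{-\beta J_{e_0}})\st_{e_0}\big)$ is a difference of
concave functions, and so is locally Lipschitz. It is nondecreasing and, by \eqref{eq:enemy},
not constant. Therefore the set
\[
\mathcal H=\{h>0:\ \sm\text{ and }\sL\text{ are differentiable at $h$, and }\sL'(h)>0\}
\]
has positive Lebesgue measure. Fix $h\in\mathcal H$, and take $\kappa=\sL'(h)/2$ and
$M=\ee^{\beta J_{e_0}}$.

We next define the local modifications of $N_n(h)$. For a finite nonempty $A\subset\G$, let
$\M_n(A)$ be the set of rooted networks on $(\Lambda_n\setminus A)\cup\{o\}$ such that:
\begin{itemize}
\item off the root, the couplings are $\beta_nJ$ and $w=\eps_n$, while $w_o\le\eps_n|A|$;
\item for $y\ne o$, $H_y=\eps_nh+\eta_y$ with $\eta_y\ge0$ and
$\eta_y+K_{oy}\le\beta_nJ(A,y)$.
\end{itemize}
This class is closed under lowering the couplings at the root. If $(N,o)\in\M_n(A)$, then both
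$(N/y,o)$ and $(N^o,y)$ belong to $\M_n(A\cup\{y\})$.

\begin{lemma}\label{lem:far}
For each $A$ there is a finite $B\supset A$ with the following property. For every $v\notin B$
and all large $n$, every $(N,o)\in\M_n(A)$ satisfies $\operatorname{cap}_{e_v}(N-o)\ge\kappa$.
\end{lemma}

\begin{proof}
Take $n$ with $A\subset\Lambda_n$. Replace $h$ by an arbitrary $s>0$, keeping $\eta$ fixed. Let
$N_-=N_n(s)-A$, and let $N_+$ be $N_n(s)$ with $A$ pinned. These two networks differ by the
field $\beta_nJ(A,\cdot)$. The values of $m_u$ and $\tau_e$ in $N-o$, and also those in
$N_n(s)$, lie between their values in $N_-$ and $N_+$. By Theorem \ref{thm:ghs} and Lemma
\ref{lem:basic}(ii),
\[
m_u(N_+)-m_u(N_-)\le\beta\ee^{\beta|J||A|}\sum_zJ(A,z)\,\chi_{uz}(N_n(s)).
\]
By Lemma \ref{lem:decay} and dominated convergence, the upper limit in $n$ of the right side
tends to $0$ as $u\to\infty$. Lemma \ref{lem:basic}(iii) transfers this to $\tau_{e_v}$.

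So for each $s$, the functions \eqref{eq:concave}, for the network $N-o$ and the edge $e_v$,
approach $\log\sm(s)$ and $\sL(s)+\log\sm(s)$ as $n\to\infty$ and then $v\to\infty$. This is
uniform in $N$. The derivative at $h$ of a concave function lies between its difference
quotients on the two sides of $h$, and the limits are differentiable at $h$. Hence
$\operatorname{cap}_{e_v}(N-o)$ approaches $\sL'(h)=2\kappa$ in the same sense.
\end{proof}

\begin{lemma}\label{lem:boot}
For every $r\ge0$ and every $A$, $\ \liminf_n\inf_{\M_n(A)}Q_r\ge0$.
\end{lemma}

\begin{proof}
The case $r=0$ follows from Lemma \ref{lem:root}(ii) and (iii). We assume the statement for $r$
and all sets, and prove it for $r+c\kappa$. This suffices, as $c\kappa>0$ does not depend on
$r$.

Fix $A$, take $B$ from Lemma \ref{lem:far}, and let $B_1\supsetneq B$ be finite. Define $Q$
using $\Pi=\{e_v:v\in B_1\setminus B\}$, and put
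\[
d_n(S)=\sup_{\M_n(S)}\max\{-Q,0\},\qquad d(S)=\limsup_nd_n(S).
\]
By Lemma \ref{lem:root}(ii) and (iii), $-Q\le(r+c\kappa)\ell'\le c_1|S|$ on $\M_n(S)$, where
$c_1$ does not depend on $n$, $S$ or $B_1$. If $S$ meets $B_1\setminus B$, then $\Phi(N-o)=0$
on $\M_n(S)$. In that case $Q=Q_r$ and $d(S)=0$.

Take $(N,o)\in\M_n(S)$ and multiply all couplings at the root by $s\in[0,1]$. At $s=0$ we have
$\ell=H_o$ and $U=0$, so $Q\ge-(r+c\kappa)\eps_n|S|$. The coefficients $\nu$ and
$(\mu-\nu)(1-\mu)$ in Lemma \ref{lem:key} are nonnegative, with sum at most $1$. Hence
\[
\frac{dQ}{ds}\ge-k(s)\,Q-\beta\sum_{y\notin S}J(S,y)\,d_n(S\cup\{y\})
\]
for some continuous $k\ge0$. Integrating, and letting $n\to\infty$ with the bound
$d_n(S\cup\{y\})\le c_1(|S|+1)$, we get
\[
d(S)\le\beta\sum_{y\notin S}J(S,y)\,d(S\cup\{y\}).
\]
For $A\subset S\subset B$ this implies
\[
d(S)\le\beta|J||B|\max_{y\in B\setminus S}d(S\cup\{y\})
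+\beta c_1(|B|+1)\,J(B,\G\setminus B_1),
\]
where the maximum is $0$ if $S=B$. Downward induction on $|S|$ gives
$d(A)\le c_2J(B,\G\setminus B_1)$, with $c_2$ independent of $B_1$.

By Lemma \ref{lem:far}, $Q=Q_{r+c\kappa}$ on $\M_n(A)$ for large $n$. Letting $B_1\uparrow\G$
completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $J_e>0$. By Lemma \ref{lem:ends}, $\st_e(h)$ tends to $\tau^0_e$ as $h\downarrow0$ and
equals $\tau_e^1$ for large $h$. So it suffices to show that $\st_e$ is constant.

\medskip\noindent\textbf{First case: $q=2$.}
The Lee--Yang theorem \cite{LY} states that $Z(N)\ne0$ when all fields have positive real part.
Root $N_n(h)$ at the origin and let $\operatorname{Re}h>0$. Then $Z^\bl=\ee^{H_o}Z(N^o)\neq0$.
Also $\ee^sZ^\bl+Z^\rd\ne0$ whenever $\operatorname{Re}s\ge0$. So $Z^\rd/Z^\bl=1/m_0-1$ is
analytic and bounded by $1$ in the half-plane. By Vitali's theorem, $1/\sm-1$ is real-analytic
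on $(0,\infty)$. It is constant for $h>|J|$, hence constant. By \eqref{eq:tm}, so is $\st_e$.

\medskip\noindent\textbf{Second case: $1<q<2$.}
Assume \eqref{eq:enemy} and let $h\in\mathcal H$. The network $N_n(h)$ rooted at the origin
belongs to $\M_n(\{0\})$. Write $f_n(h)=m_0(N_n(h))$. Lemmas \ref{lem:root}(iv) and
\ref{lem:boot} give
\[
\liminf_n\big(-f_n''(h)-rf_n'(h)\big)\ge0\qquad\text{for every }r\ge0.
\]
By concavity $f_n'(h)\to\sm'(h)$, and $\sm'(h)>0$ by \eqref{eq:tm}. Thus $-f_n''\to\infty$ on
$\mathcal H$. But $-f_n''\ge0$, and for every $h_0>0$,
\[
\int_{h_0}^\infty-f_n''(h)\,dh\le f_n'(h_0)\le1/h_0 .
\]
As $\mathcal H$ has positive measure, this contradicts Fatou's lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

Let $q>2$, so that $b>a$, and take $\beta=1$. We split a mean-field interaction over widely
separated scales, and check that its first-order transition survives. For earlier soft
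constructions of long-range interactions with phase transitions, see \cite{Isr}.

Formula \eqref{eq:psi} uses only monotonicity, so it still holds. For admissible $J$ put
\[
f_J(H)=\psi(1,H)-aH-a|J|/2,\qquad
S_\eta f(H)=\max_{u\ge0}\Big\{f(H+u)-\frac{bu^2}{2\eta}\Big\}.
\]
The function $f_J$ is nondecreasing and $b$-Lipschitz on $[0,\infty)$. For such a function $f$,
the maximizers lie in $[0,2\eta]$ and $0\le S_\eta f-f\le\eta$.

Let $D_L$ be the $2L$-step transition matrix of lazy simple random walk on $\G$. It is
invariant, symmetric, stochastic, positive semidefinite, and positive on neighbors. Its largest
entry $\varpi_L$ tends to $0$. We use its off-diagonal entries as couplings. The next lemma is
a version of the Lebowitz--Penrose theorem \cite{LP}. Its first step adapts the rank-two
approximation of \cite{BBC}.

\begin{lemma}\label{lem:LP}
For $\eta>0$ and $H\ge0$, $\ f_{J+\eta D_L}(H)\to S_\eta f_J(H)$ as $L\to\infty$.
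\end{lemma}

\begin{proof}
We work in a F\o lner set $\Lambda$ of size $n$, and write $D$ for $D_L$ restricted to
$\Lambda$. An error is \emph{negligible} if, divided by $n$, it vanishes as $n\to\infty$ and
then $L\to\infty$. Treat $J$ and $\eta D$ as parallel edges, called old and new.

If a cluster $C$ consists of $j$ old clusters and $i$ new edges, replace its weight by
$\ee^{H|C|}+\lambda^{j-i}$. This multiplies the weight by a factor in $[1/q,1]$, which is $1$
unless a new edge of $C$ lies on an open cycle. Such a cluster has more than $k$ vertices, or
contains such a cycle of length at most $k$. By domination by independent percolation, the
expected number of these clusters is at most $n/k+C_kn\varpi_L$, for every $k$. By Jensen's
inequality, the change in $\log Z$ is negligible.

Let $Z_J$ and $\av\cdot$ refer to the old network in zero field, and put $s_x=\delta_x-a$. The
number $a+s_xs_y/b$ equals $1$ for a blue pair, $1/\lambda$ for a red pair, and $0$ otherwise.
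So the modified partition function is
\[
Z_J\,\Big\langle\ee^{H\sum_x\delta_x}\prod_{\{x,y\}}
\big(1+(\ee^{\eta D_{xy}}-1)(a+s_xs_y/b)\big)\Big\rangle .
\]
Up to a negligible error, its logarithm is $\log Z_J+n(aH+a\eta/2)+\log Y$, where
\[
Y=\Big\langle\exp\Big(H\sum_xs_x+\frac\eta{2b}\,s\cdot Ds\Big)\Big\rangle .
\]
It remains to show that $\log Y-n(S_\eta f_J(H)-f_J(0))$ is negligible.

For the lower bound, apply positive semidefiniteness to $s-(bu/\eta)\mathbf1$. This gives
$\frac\eta{2b}s\cdot Ds\ge u\sum_xs_x-nbu^2/(2\eta)-o(n)$, and we optimize over $u\ge0$.

For the upper bound, let $\xi$ be a centered Gaussian vector with covariance $(\eta/b)D$. Then
$Y=\mathbb E\av{\ee^{\sum_x(H+\xi_x)s_x}}$. Since $b>a$, all joint moments of the $s_x$ are
nonnegative, so replacing $\xi_x$ by $|\xi_x|$ can only increase this. Raise the field along
$\min\{H+|\xi_x|,t\}$, $t\ge0$. Along this path $m_x\le m(1,t)$. Hence, for $\eta_1>\eta$,
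\begin{align*}
\log\av{\ee^{\sum_x(H+|\xi_x|)s_x}}&\le\sum_x\big(f_J(H+|\xi_x|)-f_J(0)\big)\\
&\le n\big(S_{\eta_1}f_J(H)-f_J(0)\big)+\frac{b\|\xi\|_2^2}{2\eta_1}.
\end{align*}
Finally, $\mathbb E\,\ee^{b\|\xi\|_2^2/(2\eta_1)}=\det(1-\eta D/\eta_1)^{-1/2}\le
\ee^{Cn\varpi_L}$, with $C$ depending only on $\eta/\eta_1$. Let $\eta_1\downarrow\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Consider continuous functions $g(t,H)$ that are convex in $t>0$, and nondecreasing and
$b$-Lipschitz in $H\ge0$. Let $S_\eta$ act on the variable $H$. Given compact intervals
$I\subset(0,\infty)$ and $W$, call $(g,\rho)$ \emph{gapped} if, for every $t\in I$ and every
maximizer $u$ in $S_\rho g(t,0)$, the subdifferential $\partial_tg(t,u)$ is disjoint from $W$.

We use the following fact \cite[Theorem D.4.4.2]{HL}. The subdifferential of the maximum of a
continuous, compactly indexed family of convex functions is the convex hull of the
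subdifferentials of the maximizing ones. We make three observations.
\begin{itemize}
\item[(a)] If $(g,\rho)$ is gapped, the one-sided derivatives of $S_\rho g(\cdot,0)$ on $I$
avoid $W$. This is immediate from the fact above.
\item[(b)] If $(g,\rho)$ is gapped and $g_L\to g$ locally uniformly, then $(g_L,\rho)$ is
gapped for large $L$. Indeed, maximizers and subgradients pass to subsequential limits.
\item[(c)] If $(g,\rho+\eta)$ is gapped, so is $(S_\eta g,\rho)$. Indeed, for a fixed sum
$u+u_1$, the cost $u^2/\rho+u_1^2/\eta$ has minimum $(u+u_1)^2/(\rho+\eta)$, attained only when
$u_1=\eta u/\rho$. Thus $S_\rho S_\eta=S_{\rho+\eta}$. If $u$ is a maximizer in
$S_\rho S_\eta g(t,0)$, then $u_1=\eta u/\rho$ is the only maximizer in $S_\eta g(t,u)$, and
$u+u_1$ is a maximizer in $S_{\rho+\eta}g(t,0)$. Hence
$\partial_tS_\eta g(t,u)=\partial_tg(t,u+u_1)$ is disjoint from $W$.
\end{itemize}

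We start from $f_0(u)=\log(\ee^u+\lambda)-au$. The ratio
\[
R(u)=\frac{f_0(u)-f_0(0)}{u^2}=\frac{ab}2+\frac{ab(b-a)}6\,u+O(u^2)
\]
tends to $0$ at infinity. As $b>a$, its maximum exceeds $R(0^+)$. Write this maximum as
$b/(2s_c)$, and write the maximizers in $S_sf_0(0)$ as $s\theta$. Then $\theta=0$ if $s<s_c$,
and $\theta>0$ if $s>s_c$. A positive maximizer satisfies $R(s\theta)\ge b/(2s)$. So there is
$\theta_0>0$ such that $\theta\notin(0,\theta_0)$ for all $s$ near $s_c$.

Put $\rho=s_c/2$ and $g_0(t,\cdot)=S_tf_0$, which is convex in $t$ by Lemma \ref{lem:LP}. Let
$I$ be a short interval centered at $\rho$, and let $W=[b\theta_0^2/6,\,b\theta_0^2/3]$. As in
(c), the maximizers in $S_\rho g_0(t,0)$ are the points $u=\rho\theta$ corresponding to
$s=t+\rho$, and the inner maximizer is $t\theta$. The envelope theorem gives
$\partial_tg_0(t,u)=b\theta^2/2$. So $(g_0,\rho)$ is gapped. The function
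$F_0=S_\rho g_0(\cdot,0)$ has slope $0$ on the left half of $I$, and slope at least
$b\theta_0^2/2$ on the right half.

For $k\ge1$ put $\rho_k=2^{1-k}\rho$ and
\[
J_k(t)=tD_{L_1}+\sum_{j=2}^k\rho_jD_{L_j},\qquad g_k(t,\cdot)=f_{J_k(t)},\qquad
F_k=S_{\rho_k}g_k(\cdot,0).
\]
Each $g_k$ is convex and $1$-Lipschitz in $t$, by Lemma \ref{lem:basic}(i). So Lemma
\ref{lem:LP} shows that $g_1\to g_0$ as $L_1\to\infty$, and that $g_k\to S_{\rho_k}g_{k-1}$ as
$L_k\to\infty$ for $k\ge2$, locally uniformly. Note that $\rho_{k-1}=2\rho_k$. By (b) and (c),
we can choose $L_1,L_2,\dots$ in turn so that every $(g_k,\rho_k)$ is gapped and
$\sum_k\sup_I|F_k-F_{k-1}|$ is as small as we wish.

The chord of $F_k$ over the left half of $I$ then has slope below $W$, and its chord over the
right half has slope above $W$. By (a), $W\subset\partial F_k(t_k)$ for some $t_k\in I$. The
couplings $J(t)=\lim_kJ_k(t)$ are admissible, and $F_k(t)\to F(t):=f_{J(t)}(0)$ uniformly.
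Hence $W\subset\partial F(t_*)$ at a limit point $t_*$ of $(t_k)$.

Suppose the free and wired measures for $J(t_*)$ were equal. As functions of $t$, $\tau_e^0$ is
lower semicontinuous, $\tau^1_e$ is upper semicontinuous, and $\tau^0_e\le\tau_e^1$. So every
$\tau_e^0$ with $D_{L_1}(e)>0$ would be continuous at $t_*$. But $F$ is an integral of
$\frac12\sum_{y\ne0}D_{L_1}(0,y)(\tau^0_{0y}-a)$, so it would be differentiable at $t_*$. This
is a contradiction.
\end{proof}

\section{Further Questions}

Uniqueness does not by itself exclude percolation at $\beta_c$, as the Ising model on $\Z$ with
$J_{xy}=|x-y|^{-2}$ shows; see \cite{Rao}. Theorem \ref{thm:main} does reduce continuity of the
transition to a statement about the free measure, for which the connection inequality of
\cite{JLS} may be useful.

\begin{question}
For the nearest-neighbor model on $\Z^d$, with $d\ge3$ and $1<q<2$, is
$\phi^0_{\beta_c}[0\lr\infty]=0$?
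\end{question}

The couplings in Theorem \ref{thm:sharp} have infinite range, which is unavoidable on $\Z$.

\begin{question}
On $\Z^d$ with $d\ge2$, can they be taken of finite range for every real $q>2$?
\end{question}

Finally, Raoufi's converse question \cite[Question 1]{Rao} is not addressed here. It makes
sense throughout our range.

\begin{question}
Let $1<q\le2$. Does the nearest-neighbor model on every non-amenable transitive graph have
$\phi^0_\beta\ne\phi^1_\beta$ for some $\beta$?
\end{question}

\begin{thebibliography}{99}\small
\bibitem{Aiz} M. Aizenman, Translation invariance and instability of phase coexistence in the
two dimensional Ising system, \emph{Comm. Math. Phys.} 73 (1980).
\bibitem{ABF} M. Aizenman, D. Barsky, R. Fern\'andez, The phase transition in a general class
of Ising-type models is sharp, \emph{J. Stat. Phys.} 47 (1987).
\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of
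Ising model's spontaneous magnetization, \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{AF} M. Aizenman, R. Fern\'andez, On the critical behavior of the magnetization in
high-dimensional Ising models, \emph{J. Stat. Phys.} 44 (1986).
\bibitem{BBC} F. Bencs, M. Borb\'enyi, P. Csikv\'ari, Random cluster model on regular graphs,
\emph{Comm. Math. Phys.} 399 (2023).
\bibitem{BC} M. Biskup, L. Chayes, Rigorous analysis of discontinuous phase transitions via
mean-field bounds, \emph{Comm. Math. Phys.} 238 (2003).
\bibitem{Bod} T. Bodineau, Translation invariant Gibbs states for the Ising model,
\emph{Probab. Theory Related Fields} 135 (2006).
\bibitem{BGJ} B. Bollob\'as, G. Grimmett, S. Janson, The random-cluster model on the complete
graph, \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion,
Discontinuity of the phase transition for the planar random-cluster and Potts models with
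$q>4$, arXiv:1611.09877.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition
for planar random-cluster and Potts models with $1\le q\le4$, \emph{Comm. Math. Phys.} 349
(2017).
\bibitem{GM} T. Gobron, I. Merola, First-order phase transition in Potts models with
finite-range interactions, \emph{J. Stat. Phys.} 126 (2007).
\bibitem{Gra} R. Graham, Correlation inequalities for the truncated two-point function of an
Ising ferromagnet, \emph{J. Stat. Phys.} 29 (1982).
\bibitem{GHS} R. Griffiths, C. Hurst, S. Sherman, Concavity of magnetization of an Ising
ferromagnet in a positive external field, \emph{J. Math. Phys.} 11 (1970).
\bibitem{Gri95} G. Grimmett, The stochastic random-cluster process and the uniqueness of
random-cluster measures, \emph{Ann. Probab.} 23 (1995).
\bibitem{Gri06} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{GPPS} T. Gunaratnam, C. Panagiotis, R. Panis, F. Severo, Random tangled currents for
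$\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition,
arXiv:2211.00319.
\bibitem{Hag} O. H\"aggstr\"om, Positive correlations in the fuzzy Potts model,
\emph{Ann. Appl. Probab.} 9 (1999).
\bibitem{HJL} O. H\"aggstr\"om, J. Jonasson, R. Lyons, Coupling and Bernoullicity in
random-cluster and Potts models, \emph{Bernoulli} 8 (2002).
\bibitem{HK1} U. T. Hansen, F. R. Klausen, The supercritical loop O(1) and random current
models: uniqueness and mixing, arXiv:2603.28520.
\bibitem{HK2} U. T. Hansen, F. R. Klausen, The end of the double random current,
arXiv:2607.07616.
\bibitem{Hig} Y. Higuchi, On the absence of non-translation invariant Gibbs states for the
two-dimensional Ising model, in \emph{Random Fields}, North-Holland, 1981.
\bibitem{HL} J.-B. Hiriart-Urruty, C. Lemar\'echal, \emph{Fundamentals of Convex Analysis},
Springer, 2001.
\bibitem{Isr} R. Israel, Existence of phase transitions for long-range interactions,
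\emph{Comm. Math. Phys.} 43 (1975).
\bibitem{JLS} J. Jiang, S. Lang, Y. Sun, A connection inequality for the random-cluster model,
arXiv:2610.26419.
\bibitem{Leb} J. Lebowitz, Coexistence of phases in Ising ferromagnets, \emph{J. Stat. Phys.}
16 (1977).
\bibitem{LP} J. Lebowitz, O. Penrose, Rigorous treatment of the van der Waals--Maxwell theory
of the liquid-vapor transition, \emph{J. Math. Phys.} 7 (1966).
\bibitem{LY} T. D. Lee, C. N. Yang, Statistical theory of equations of state and phase
transitions II, \emph{Phys. Rev.} 87 (1952).
\bibitem{Rao} A. Raoufi, Translation-invariant Gibbs states of the Ising model: general
setting, \emph{Ann. Probab.} 48 (2020). Numbering as in arXiv:1710.07608.
\end{thebibliography}
\end{document}
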